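\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\im}{{\rm Im}\,}
\newcommand{\mes}{{\rm mes}\,}
\newcommand{\dist}{{\rm dist}}
\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Le}{Lemma}[section]
\newtheorem{Pro}{Proposition}[section]
\newtheorem{Cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{Rem}{Remark}[section]
\numberwithin{equation}{section}
\title[Complex WKB method and the skew-shift]{The complex WKB method and the skew-shift Schr\"odinger operator at weak coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
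We consider the discrete Schr\"odinger operator with potential $2\lambda\cos2\pi\big(x+ny+\binom n2\omega\big)$, where $\lambda>0$ is small and $\omega$ is Diophantine. When $\omega$ is close to a rational number, the eigenvalue equation reduces to a difference equation with a small step and pairs of turning points. We estimate its solutions in a complex strip independent of the step. We deduce that the Lyapunov exponent obeys the Figotin--Pastur law $L(E)\sim\lambda^2/(4-E^2)$ at every energy of an explicit union of intervals, and that Anderson localization holds there. For small $\omega$, only neighborhoods of $E=0,\pm2$ are left out. The results cover a set of frequencies of positive measure at each small coupling, and each frequency of a set of Hausdorff dimension one at arbitrarily small couplings.
\end{abstract}
\maketitle

\section{Introduction, Preliminaries, and Main Results}

\subsection{The problem}
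We study the skew-shift Schr\"odinger operator in $\ell^2(\Z)$,
\begin{equation}\label{eq:main}
(H\psi)_n=\psi_{n+1}+\psi_{n-1}+2\lambda\cos(2\pi x_n)\psi_n,\qquad x_n=x+ny+\tbinom n2\omega,
\end{equation}
where $\omega$ is irrational, $x,y\in\T=\R/\Z$, and the coupling $\lambda>0$ is small.

Without the quadratic term in $x_n$, this is the almost Mathieu operator, whose Lyapunov exponent vanishes on the spectrum if $\lambda\le1$. With this term, the potential is conjectured to act as a random one: for any $\lambda>0$, one expects a positive Lyapunov exponent and Anderson localization, see \cite[Chapter 15]{B3} and \cite{D,HLS2}. For independent centered random potentials of the same variance $2\lambda^2$, the Lyapunov exponent obeys the Figotin--Pastur law \cite{PF}
\begin{equation}\label{eq:FP}
L(E)\sim\frac{\lambda^2}{4-E^2},\qquad \lambda\to0,\quad 0<|E|<2.
\end{equation}
A law of this type for \eqref{eq:main} is conjectured in \cite{HLS2}.

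This paper is devoted to the proof of \eqref{eq:FP} and of localization, on whole intervals of energies, for Diophantine frequencies close to rational numbers. We first recall some definitions and list our assumptions. Then we state the results.

\subsection{Transfer matrices}
Let $T(x,y)=(x+y,y+\omega)$, so that $x_n$ is the first coordinate of $T^n(x,y)$. We put
\[
A(x)=\begin{pmatrix}E-2\lambda\cos2\pi x&-1\\1&0\end{pmatrix},\qquad M_n(x,y)=A(x_{n-1})\cdots A(x_0).
\]
If $H\psi=E\psi$ and $\Psi_n=(\psi_n,\psi_{n-1})^t$, then $\Psi_n=M_n\Psi_0$. We set
\[
u_n=\frac1n\log\|M_n\|,\qquad L_n=\int_{\T^2}u_n\,dx\,dy,\qquad L=\lim_{n\to\infty}L_n .
\]
The number $L=L(E)$ is the {\it Lyapunov exponent}.

\subsection{Our assumptions}
We fix $\varepsilon,\delta\in(0,1)$ and an integer $\nu\ge3$.

\subsubsection{The frequency}
We impose the Diophantine condition
\begin{equation}\label{eq:D}
\dist(l\omega,\Z)\ge\lambda^\nu l^{-\nu},\qquad l=1,2,\dots,
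\end{equation}
and we assume that there are coprime integers $p$ and $q\ge1$ such that
\begin{equation}\label{eq:R}
q\le\lambda^{-2+\varepsilon},\qquad |q\omega-p|\le\lambda^{2+\varepsilon}.
\end{equation}
By Dirichlet's theorem, every $\omega$ satisfies \eqref{eq:R} with $\varepsilon=0$.

\subsubsection{The energy}
We consider the energies in
\[
\cE_\delta=\{2\cos k:\ 0<k<\pi,\ \ \sin k\ge\delta,\ \ |\sin2qk|\ge\delta\}.
\]
This set consists of at most $2q$ intervals. It carries all but $O(\delta)$ of the density of states, see Remark~\ref{rem:ids}.

\subsection{Notations}
We write $e(x)=e^{2\pi ix}$, $\sigma_3={\rm diag}(1,-1)$, and
\[
\beta=\frac{\varepsilon}{100},\qquad g=\frac{\lambda}{2\sin k},\quad\text{so that}\quad g^2=\frac{\lambda^2}{4-E^2}.
\]
Norms of matrices are operator norms. The positive constants $C$, $c$, and those implied in $O(\cdot)$, depend only on $\varepsilon$, $\delta$ and $\nu$. In the proofs, $\lambda$ is always sufficiently small in terms of these three numbers.

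\subsection{The Lyapunov exponent and the eigenfunctions}
\subsubsection{The results}
Our main result is
\begin{Th}\label{th:L}
There is $\lambda_0=\lambda_0(\varepsilon,\delta,\nu)>0$ such that, if $0<\lambda<\lambda_0$ and $\omega$ satisfies \eqref{eq:D} and \eqref{eq:R}, then
\[
\left|L(E)-\frac{\lambda^2}{4-E^2}\right|\le3\lambda^{\beta}\,\frac{\lambda^2}{4-E^2}\qquad\text{for every } E\in\cE_\delta .
\]
\end{Th}
\noindent We also prove
\begin{Th}\label{th:AL}
One can choose $\lambda_0$ so that, under the same hypotheses, for every $x$ and almost every $y$, the spectrum of $H$ in $\cE_\delta$ is pure point and the corresponding eigenfunctions decay exponentially.
\end{Th}

Condition \eqref{eq:D} fails on a subset of $[0,1]$ of measure at most $3\lambda^\nu$. So, taking $p=0$ and $q=1$, we get
\begin{Cor}
Let $\lambda$ be sufficiently small. For all $\omega\in(0,\lambda^{2+\varepsilon}]$ outside a set of measure at most $3\lambda^\nu$, the conclusions of both theorems hold on $\{\delta\le|E|\le2-\delta\}$.
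\end{Cor}
\noindent One can also keep the frequency fixed.
\begin{Cor}\label{cor:2}
Let $\omega$ be Diophantine, let $a>0$, and assume that $|q\omega-p|\le q^{-1-a}$ for infinitely many coprime $p,q$. Choose $\varepsilon$ so that $(1+a)(2-\varepsilon)>2+\varepsilon$. Then, for all sufficiently large such $q$, the conclusions of both theorems hold for
\[
q^{-\frac{1+a}{2+\varepsilon}}\le\lambda\le q^{-\frac1{2-\varepsilon}}.
\]
\end{Cor}
\noindent By the Jarn\'{\i}k--Besicovitch theorem, the frequencies to which this applies for some $a>0$ form a set of Hausdorff dimension one.

We do not prove the full conjecture. We say nothing about the energies outside $\cE_\delta$, or about frequencies that violate \eqref{eq:R}, such as the golden mean.

\subsubsection{Ideas of the proof}
Grouping the transfer matrices by $q$, we obtain a difference equation with the small step $h=q(q\omega-p)$. It has a slow variable $z$ and a fast phase $x$. Its turning points come in pairs, and each pair bounds a barrier in which solutions grow exponentially. The sum of the tunneling actions gives \eqref{eq:FP}. The difficulty is resonant tunneling: at some energy, two consecutive barriers might cancel each other for all $x$.

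To exclude this, we use a bound resembling those of Fedotov and Klopp \cite{FK}. They study a difference equation in a complex domain independent of $h$, measure solutions against one WKB weight uniformly across a turning point, and let complex analysis replace the resummation of series. Their theorem does not apply here, since our coefficients oscillate with $x$ and our turning points merge as $\lambda\to0$. But we need only the uniform bound, not the Airy expansions, and we prove it directly in section~\ref{s:strip}, for $x$ in a fixed complex strip.

By analyticity, it then suffices to find {\it one} real $x$ at which two consecutive barriers do not cancel. Such a point exists at every $E\in\cE_\delta$, because the growing directions of these barriers rotate in opposite senses as $x$ varies (section~\ref{s:finite}). Theorem~\ref{th:L} follows by induction on scales in section~\ref{s:main}, and Theorem~\ref{th:AL} is proved in section~\ref{s:AL}. Two arithmetic lemmas are postponed to section~\ref{s:arith}.

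\subsection{Related results}
Herman's bound $L\ge\log\lambda$ \cite{H} gives positivity for $\lambda>1$. For large $\lambda$, Bourgain, Goldstein and Schlag \cite{BGS} proved localization for most frequencies and phases. Our induction is a version of theirs, and section~\ref{s:AL} follows the scheme of \cite{BG}. Unlike in these papers, the frequency stays fixed when we eliminate double resonances.

The closest earlier results are due to Bourgain \cite{B1,B2}. For small $\lambda$ and small Diophantine $\omega$, he proved positivity of $L$ outside a set of energies of small measure. For a set of frequencies of positive measure, he obtained point spectrum whose closure has positive measure. In Theorem~\ref{th:L}, there are no exceptional energies in $\cE_\delta$, the exponent is computed, and $\omega$ need not be small.

Han, Lemm and Schlag gave a conditional finite-size criterion for positivity \cite{HLS1} and perturbative evidence for a $\lambda^2$ law \cite{HLS2}. Kr\"uger \cite{K} proved positivity at small coupling, in part of the spectrum, for a different skew-shift potential. Recently, Shi and Wen \cite{SW} proved localization at all couplings for the potential $\tan\pi(\theta+n^2\alpha)$; further all-coupling results for quadratic skew-shift operators are in \cite{Q}. These localization theorems concern almost every frequency, whereas the frequencies of Corollary~\ref{cor:2} form a null set. For strongly mixing potentials, the Figotin--Pastur law was proved in \cite{CS,BS}.

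The picture of successive barriers is due to Thouless \cite{T2}, who used it heuristically for the potentials $\cos(\alpha n^s)$, $1<s<2$, of \cite{GF}. The rotation of the growing directions is the mechanism of his adiabatic pump \cite{T1}.

We know of no earlier proof of \eqref{eq:FP} for the operator \eqref{eq:main} on an interval of energies.

\section{Two classical tools}
The first tool is Cartan's estimate \cite[Lecture 11]{L}.
\begin{Le}\label{le:Cartan}
Let $f$ be a matrix function analytic for $|\zeta-\zeta_0|\le6r$, where $\zeta_0\in\R$. Assume that $\log\|f\|\le M$ in this disk and that $\log\|f(\zeta_0)\|\ge M-m$, $m>0$. Then, for $t>0$,
\[
\mes\{x\in[\zeta_0-r,\zeta_0+r]:\ \log\|f(x)\|<M-tm\}\le Cre^{-ct}.
\]
\end{Le}
\noindent The matrix case follows from the scalar one applied to $\langle fa,b\rangle$, where the unit vectors $a,b$ realize the norm of $f(\zeta_0)$.

The second tool is the avalanche principle \cite[Proposition 2.2]{GS}.
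\begin{Le}\label{le:AP}
Let $A_1,\dots,A_m\in SL(2,\R)$, and let $\mu>m$ be sufficiently large. Assume that $\|A_j\|\ge\mu$ and $\|A_{j+1}\|\|A_j\|<\sqrt\mu\,\|A_{j+1}A_j\|$ for all $j$. Then
\[
\log\|A_m\cdots A_1\|=\sum_{j=1}^{m-1}\log\|A_{j+1}A_j\|-\sum_{j=2}^{m-1}\log\|A_j\|+O(m/\mu).
\]
\end{Le}
\noindent It holds also in $SU(1,1)$, which is unitarily conjugate to $SL(2,\R)$.

\section{Reduction to an equation with a small step}
\subsection{The equation}
Let $E=2\cos k\in\cE_\delta$. We put
\[
\kappa=qk,\qquad R=e^{i\kappa\sigma_3},\qquad z=qy+\tbinom q2\omega,\qquad h=q(q\omega-p),
\]
where $y$ is now not reduced modulo $1$. Changing the signs of $\omega,p,x,y$ does not change $H$, so we assume that $h>0$. Let
\[
Q=\begin{pmatrix}1&1\\e^{-ik}&e^{ik}\end{pmatrix},\qquad B(x,z)=Q^{-1}M_q(x,y)Q .
\]
One has $\|Q^{\pm1}\|\le C$, and a direct computation gives
\begin{equation}\label{eq:B}
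B=R\,(I+X_{q-1})\cdots(I+X_0),\qquad X_n=2ig\cos(2\pi x_n)\begin{pmatrix}1&e^{-2ink}\\-e^{2ink}&-1\end{pmatrix}.
\end{equation}
Modulo $\Z^2$, one has $T^q(x,y)=(x+z,y+h/q)$. Thus, we are led to the equation
\[
\Phi(x+z,z+h)=B(x,z)\,\Phi(x,z).
\]
We set $S(x,z)=(x+z,z+h)$ and $(\xi_n,z_n)=S^n(x,z)$. For an interval of integers $J=[a,b)$, we write
\[
B_J=B(\xi_{b-1},z_{b-1})\cdots B(\xi_a,z_a).
\]
Then $B_{[0,n)}=Q^{-1}M_{qn}Q$. Note that $z_n=z+nh$ and that $\xi_n-x$ is independent of $x$.

A matrix function is {\it of real type} if, for real arguments, it preserves the plane $\{(\zeta,\bar\zeta)^t:\zeta\in\C\}$. The function $B$ is of real type and $\det B=1$, i.e., $B\in SU(1,1)$ for real $x,z$.

\subsection{The parameters}
We use the notations
\[
G=g\sqrt q,\qquad \Lambda=G^2/h,\qquad \ell=\log(1/\lambda),\qquad \eta=G\ell^2,\qquad w=\lambda^{\varepsilon/15}.
\]
Conditions \eqref{eq:D} and \eqref{eq:R} imply that
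\begin{equation}\label{eq:par}
G\ge\lambda/2,\qquad G\ell^4\le w^7,\qquad \Lambda\ge w^{-14},\qquad \lambda^{3\nu}\le h\le G^2 .
\end{equation}
We use these relations, and the identity $\eta^2/h=\ell^4\Lambda$, without further mention.

\subsection{The resonances}
For $s=\pm1$, let $\cR_s=s\kappa/\pi+\Z$, and let $\cR=\Z\cup\cR_1\cup\cR_{-1}$. As $|\sin2\kappa|\ge\delta$, each interval $(j/2,(j+1)/2)$, $j\in\Z$, contains exactly one point of $\cR_1\cup\cR_{-1}$. This point is at distance at least $c$ from the ends, and the corresponding sign $s$ alternates with $j$.

Let $F_j$ be the term of degree $j$ in $g$ in the expansion of $R^{-1}B$. The matrix $F_1$ is traceless and contains only the harmonics $e(\pm x)$, while $F_2$ contains only $1$ and $e(\pm2x)$. In section~\ref{s:arith}, we prove
\begin{Le}\label{le:Gauss}
For $|\im x|\le4$ and $|\im z|\le1$, one has
\[
B=R\,(I+F_1+F_2+O(\eta^3)),\qquad F_1=O(\eta),\quad F_2=O(\eta^2).
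\]
If $z\in\cR_s$, the coefficient of $e(sx)$ in the entry $(1,2)$ of $F_1$ has modulus $G+O(\eta^2)$.
\end{Le}
\begin{Rem}\label{rem:ids}
The same proof shows that $(I+X_{n-1})\cdots(I+X_0)=I+O(\eta)$ for all $n\le q$. So the Pr\"ufer angle increases by $qk+O(\eta)$ in $q$ steps, and on $\cE_\delta$ the integrated density of states differs from the free one by $O(\eta/q)$. Hence $\cE_\delta$ has mass $1-O(\delta)$.
\end{Rem}

\section{Estimates in a complex strip}\label{s:strip}
\subsection{The result of this section and its proof up to three lemmas}
For $z_*\in\cR_s$ and real $z$ with $|z-z_*|\le w$, we put
\[
\theta=\pi s(z_*-z),\qquad b_\pm=G\pm\sin\theta,\qquad \cM(z)=\begin{pmatrix}\cos\theta&b_-\\b_+&\cos\theta\end{pmatrix}.
\]
The eigenvalues of $\cM$ are $\cos\theta\pm\sqrt{b_+b_-}$. They coincide at the two {\it turning points} $\sin\theta=\pm G$. The segment between these points is the {\it barrier} at $z_*$. We define $\gamma(z)=\sqrt{G^2-\sin^2\theta}$ on the barriers and $\gamma(z)=0$ elsewhere, and set
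\[
\Gamma_J=\sum_{n\in J}\gamma(z_n).
\]
The number $e^{\Gamma_J}$ is our WKB weight. In this section, $h|J|\le2$, and the orbit $(\xi_n,z_n)$ starts at a point with $z\in\R$ and $|\im x|\le3$. One has
\begin{Pro}\label{pro:upper}
$\log\|B_J\|\le\Gamma_J+w^{1/3}\Lambda$.
\end{Pro}
\noindent This follows from three statements.
\begin{Le}\label{le:reg}
If $\dist(z_n,\cR)\ge w$ for all $n\in J$, then $\log\|B_J\|\le C\ell^4w\Lambda$.
\end{Le}
\begin{Le}\label{le:forward}
If $l\in\Z$ and $|z_n-l|\le w$ for all $n\in J$, then $\log\|B_J\|\le C\ell^4w^{1/2}\Lambda$.
\end{Le}
\begin{Le}\label{le:turn}
Let $z_*\in\cR_s$. There are $\varphi\in\R$ and a matrix function $W(x,z)=O(\eta)$ of real type, $1$-periodic in $x$ and defined for $|\im x|\le3$, $|z-z_*|\le c$, such that
\begin{equation}\label{eq:U}
U(x,z)=e^{W(x,z)}\,e^{i(\pi sx+\varphi)\sigma_3}\begin{pmatrix}1&i\\1&-i\end{pmatrix}
\end{equation}
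satisfies, for real $z$ with $|z-z_*|\le w$,
\begin{equation}\label{eq:model}
\pm(U\circ S)^{-1}BU=\cM(z)+O(\eta^2).
\end{equation}
The sign depends only on $z_*$. If $|z_n-z_*|\le w$ for all $n\in J$, then $\log\|B_J\|\le\Gamma_J+C\ell^4w\Lambda$.
\end{Le}
\noindent Indeed, $J$ splits into a bounded number of intervals, each covered by one of the lemmas, and $C\ell^4w^{1/2}\le w^{1/3}$. \qed

\subsection{Conjugations}
Replacing $B$ by $(V\circ S)^{-1}BV$ with $\|V^{\pm1}\|\le C$ changes $\log\|B_J\|$ by $O(1)$. We choose $V$ as follows. Let $F=\sum_mF^m(z)e(mx)$ be a traceless trigonometric polynomial of real type. Define $W$ by
\begin{equation}\label{eq:hom}
W^m_{ab}=F^m_{ab}/d^m_{ab},\qquad d^m_{ab}(z)=e(mz)\,e^{2i(a-b)\kappa}-1,\qquad a,b\in\{1,2\},
\end{equation}
omitting the terms with $F^m_{ab}\equiv0$. Then $W$ is traceless and of real type, and $R^{-1}W(x+z,z)R=W+F$. Hence, if $W$ and $F$ are bounded,
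\begin{equation}\label{eq:conj}
e^{-W\circ S}\,R=R\,e^{-W-F}+O(h\sup\|\partial_zW\|),
\end{equation}
the supremum being taken over $[z,z+h]$. So the conjugation by $e^W$ removes $F$ from $R^{-1}B$ to first order.

The zeros of $d^{\pm1}_{ab}$ are simple and lie in $\cR$, and those of $d^{\pm2}_{ab}$ are simple and lie in $\frac12\cR$. Also, $|d^0_{12}|=|d^0_{21}|\ge\delta$.

\subsection{Proof of Lemma~\ref{le:reg}}
{\bf 1.} \ We apply \eqref{eq:hom} to $F_1$. For complex $z$ with $|\im z|\le1$ and $\dist(z,\cR)\ge w/2$, we get $W=O(\eta/w)$. By \eqref{eq:conj} and the Cauchy estimates, for real $z$ with $\dist(z,\cR)\ge w$,
\[
B':=e^{-W\circ S}Be^W=R\,(I+F'+O(\eta^3w^{-3})).
\]
Here $F'=O(\eta^2w^{-2})$ is the term of degree two in $g$ of $e^{-W-F_1}R^{-1}Be^W$. This last matrix has determinant one for all $g$ and has no term of degree one. Therefore, $F'$ is traceless. It is of real type and contains only the harmonics $m=0,\pm2$.

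{\bf 2.} \ The indices with $\dist(z_n,\frac12\cR)<w^3$ form a bounded number of intervals of total length at most $Cw^3/h$. On them we use $\|B'\|\le1+C\eta^2w^{-2}$. They contribute at most $C\eta^2w/h$ to $\log\|B_J\|$.

{\bf 3.} \ On the other intervals, we apply \eqref{eq:hom} to $F'-F''$, where $F''$ is the diagonal part of the mean of $F'$ in $x$. The resulting $W'$ is $O(\eta^2w^{-5})$, and $\partial_zW'=O(\eta^2w^{-8})$. As $\eta\le w^7$, we obtain
\[
e^{-W'\circ S}B'e^{W'}=R\,(I+F''+O(\eta^2w)).
\]
Being diagonal, traceless, of real type and independent of $x$, the matrix $F''$ is purely imaginary. So $\|I+F''\|\le1+C\eta^4w^{-4}$. These intervals also contribute at most $C\eta^2w/h$. \qed

\subsection{Proof of Lemma~\ref{le:forward}}
As $B$ is $1$-periodic in $x$, we may shift $z$ and assume that $l=0$. For complex $x$, the diagonal entries of $B$ now produce a large transient growth. We first make the coupling between them exponentially small, by an iteration of Neishtadt type \cite{N}.

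{\bf 1.} \ Let $V=\left(\begin{smallmatrix}1&0\\f&1\end{smallmatrix}\right)$. The entry $(2,1)$ of $(V\circ S)^{-1}BV$ equals
\[
\cD(f)=B_{21}+B_{22}f-(f\circ S)(B_{11}+B_{12}f).
\]
Let $j_0=\lfloor c_0/w\rfloor$ with a small constant $c_0$, and put
\[
\Omega_j=\{(x,z)\in\C^2:\ |\im x|\le4-j/j_0,\ \ |z|\le(2-j/j_0)w\},\qquad 0\le j\le j_0 .
\]
We define $f_0=0$ and $f_{j+1}=f_j+\mu_j$, where $\mu_j=\cD(f_j)/(2i\sin\kappa)$ on $\Omega_j$. On $\Omega_{j+1}$, the map $S$ moves each variable by less than half of its distance to the boundary of $\Omega_j$. As long as $|f_j|,|f_{j+1}|\le1$, we have there
\[
\cD(f_{j+1})=e^{i\kappa}(\mu_j-\mu_j\circ S)+O\big(\eta\sup\nolimits_{\Omega_j}|\mu_j|\big).
\]
By the Cauchy estimates, $|\mu_j-\mu_j\circ S|\le Cj_0(w+h/w)\sup_{\Omega_j}|\mu_j|$. So, if $c_0$ is small, $\sup|\cD(f_j)|$ is at least halved at each step. Since $\cD(0)=O(\eta)$, all the $f_j$ are $O(\eta)$, and $|\cD(f_{j_0})|\le e^{-c/w}$ on $\Omega_{j_0}$.

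Thus $B$ is conjugate to $\tilde B+O(e^{-c/w})$, where $\tilde B$ is bounded, upper triangular, and
\begin{equation}\label{eq:diag}
|\tilde B_{aa}|=\big|\exp\big((F_1)_{aa}+O(\eta^2)\big)\big|,\qquad a=1,2 .
\end{equation}

{\bf 2.} \ Put $w_0=\eta w^{1/2}$. For $|z_n|<w_0$, we use $\|B\|\le1+C\eta$. These indices contribute at most $C\eta w_0/h=C\ell^4w^{1/2}\Lambda$.

{\bf 3.} \ Consider an interval of indices on which $w_0\le|z_n|\le w$. The differences $\xi_{n+1}-\xi_n=z_n$ are monotone, so the Kusmin--Landau inequality \cite[Chapter 8]{IK} gives $|\sum e(\pm\xi_n)|\le C/w_0$ on each subinterval. The Fourier coefficients of $F_1$ and their total variations on $[-w,w]$ are $O(\eta)$. Summation by parts yields $|\sum(F_1)_{aa}(\xi_n,z_n)|\le Cw^{-1/2}$.

By \eqref{eq:diag} and triangularity, a product of $m\le2/h$ consecutive matrices $\tilde B$ has norm at most $K_0e^{C\eta^2m}$, where $K_0=\exp(Cw^{-1/2})$. Expanding the perturbed product, we see that the terms $O(e^{-c/w})$ multiply this bound by at most $(1+CK_0e^{-c/w})^m\le2$. As $m\le Cw/h$, these indices contribute at most $Cw^{-1/2}+C\ell^4w\Lambda$. \qed

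\subsection{Proof of Lemma~\ref{le:turn}}
{\bf 1.} \ Among the $d^{\pm1}_{ab}$, only $d^s_{12}$ and $d^{-s}_{21}$ vanish near $z_*$. As in \cite[\S3.2]{FK}, we divide with a remainder. Let $b$ be the coefficient of $e(sx)$ in $(F_1)_{12}$ at $z_*$, and let
\[
F_*=\begin{pmatrix}0&be^{-i\theta}e(sx)\\ \bar be^{i\theta}e(-sx)&0\end{pmatrix}.
\]
We apply \eqref{eq:hom} to $F_1-F_*$. The singularities at $z_*$ are removable. By the maximum principle, $W$ and $\partial_zW$ are $O(\eta)$ in a complex disk $|z-z_*|\le c$. Therefore,
\[
e^{-W\circ S}Be^W=R\,(I+F_*)+O(\eta^2).
\]
Write $b=i|b|e^{2i\varphi}$. As $\kappa-\pi sz\in\theta+\pi\Z$, the conjugation by $e^{i(\pi sx+\varphi)\sigma_3}$ turns $R(I+F_*)$ into
\[
\pm\begin{pmatrix}e^{i\theta}&i|b|\\-i|b|&e^{-i\theta}\end{pmatrix}.
\]
Conjugating by the last factor in \eqref{eq:U} and using $|b|=G+O(\eta^2)$, we get \eqref{eq:model}.

{\bf 2.} \ To cross the turning points, we use the WKB amplitudes $|b_+/b_-|^{\pm1/4}$, truncated where they blow up. Put $\tilde b_\pm=b_\pm$ if $|b_\pm|\ge\eta^2$, and $\tilde b_\pm=\eta^2$ otherwise. Formula \eqref{eq:model} remains true for the matrix $\tilde\cM$ with entries $\tilde b_\pm$. Let
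\[
a=|\tilde b_+/\tilde b_-|^{1/4},\qquad \Delta={\rm diag}(a^{-1},a),\qquad \chi=1+|G/\tilde b_+|^{1/2}+|G/\tilde b_-|^{1/2}.
\]
As $b_++b_-=2G$, one has $a^{\pm2}\le C\chi$.

The matrix $\Delta^{-1}\tilde\cM\Delta$ is normal. If $\tilde b_+\tilde b_-<0$, no truncation has occurred, and its norm is $\sqrt{1-G^2}$. Otherwise, its norm is $\cos\theta+(\tilde b_+\tilde b_-)^{1/2}\le1+\gamma+C\eta^2\chi$. In both cases,
\[
\|\Delta^{-1}(\tilde\cM+O(\eta^2))\Delta\|\le\exp(\gamma+C\eta^2\chi).
\]

{\bf 3.} \ Each of the functions $|\tilde b_\pm|$ has two intervals of monotonicity and takes values in $[\eta^2,1]$. Comparing with an integral, we get
\[
\sum_{n\in J}\chi(z_n)\le C(w+\sqrt{Gw})/h+C\sqrt G/\eta\le Cw/h .
\]
For the same reason, the supremum and the total variation of $|\log a|$ and of $\log a$ are $O(\ell)$. So the factors $\Delta(z_n)^{-1}\Delta(z_{n-1})$ and the two end factors contribute $O(\ell)$. Altogether, $\log\|B_J\|\le\Gamma_J+C\eta^2w/h+C\ell$. \qed

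\section{Growth through finitely many barriers}\label{s:finite}
\subsection{The result of this section}
We prove
\begin{Pro}\label{pro:initial}
Let $E\in\cE_\delta$, $y\in\R$ and $\lambda^{-5\nu}\le N\le\exp(\lambda^{-\beta})$. Then
\[
\mes\{x\in\T:\ |u_N(x,y)-g^2|>\lambda^\beta g^2\}\le\exp(-\lambda^{-\beta}).
\]
\end{Pro}
\noindent Below, $y$, and hence $z$, is fixed. We put
\[
J_j=\{n:\ j/2\le z_n<(j+1)/2\},\qquad P_j(x)=B_{J_j}.
\]
Each $J_j$ corresponds to exactly one barrier.

\subsection{One barrier}
The {\it core} $I_j$ is the set of $n\in J_j$ such that $z_n$ lies in the barrier and $|\sin\theta(z_n)|\le(1-w)G$. The integral of $\gamma$ over a barrier equals $\frac12G^2(1+O(G^2))$. Therefore,
\begin{equation}\label{eq:Gamma}
\Gamma_{J_j}=\tfrac12\Lambda+O(w\Lambda),\qquad \Gamma_{I_j}=\tfrac12\Lambda+O(w\Lambda).
\end{equation}
Let $\cM_j(x)$ be the ordered product of the matrices \eqref{eq:model} at the points $(\xi_n,z_n)$, $n\in I_j$. It is $1$-periodic in $x$.
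\begin{Le}\label{le:one}
Let $x\in\R$, and let $v$ have positive entries. Then $v'=\cM_j(x)v$ has positive entries, and $\sqrt{v_1'v_2'}\ge e^{(1-Cw)\Lambda/2}\sqrt{v_1v_2}$.
\end{Le}
\begin{proof}
For real $x$, each factor $(m_{ab})$ of $\cM_j$ is real. On the core, $wb_\pm\ge w^2G\gg\eta^2$. So $m_{11},m_{22}\ge1-C\eta^2$, $m_{12}\ge(1-w)b_-$ and $m_{21}\ge(1-w)b_+$. By the Cauchy--Schwarz inequality, this factor multiplies $\sqrt{v_1v_2}$ by at least
\[
\sqrt{m_{11}m_{22}}+\sqrt{m_{12}m_{21}}\ge\exp((1-w)\gamma-C\eta^2).
\]
It remains to use \eqref{eq:Gamma} and $|I_j|\le CG/h$.
\end{proof}

\subsection{Two barriers}
\begin{Le}\label{le:two}
For each $j$, there is $x\in\R$ such that $\log\|P_{j+1}P_j\|\ge(1-7w^{1/3})\Lambda$.
\end{Le}
\begin{proof}
Let $I_j=[n_1,n_2)$ and $I_{j+1}=[n_3,n_4)$. Let $U$ and $U'$ be the matrices \eqref{eq:U} of the two barriers. They correspond to opposite signs, $s$ and $-s$. For $x\in[0,1]$, consider the nonzero real vectors
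\[
v(x)=\cM_j(x)\binom11,\qquad v'(x)=U'(\xi_{n_3},z_{n_3})^{-1}\,B_{[n_2,n_3)}\,U(\xi_{n_2},z_{n_2})\,v(x).
\]

{\bf 1.} \ We compute the increment of $\arg v'$ as $x$ goes from $0$ to $1$. We identify $(v_1,v_2)^t$ and $(\zeta,\bar\zeta)^t$ with $\zeta=v_1+iv_2$. The increment of $\arg v$ is zero, as $v$ is periodic and stays in the positive quadrant.

The vector $v'$ is obtained from $v$ by maps of two kinds. The maps $B$, $e^W$ and $e^{-W'}$ are $1$-periodic in $x$ and within $O(\eta)$ of constant rotations. They do not change the increment of the argument of a periodic or antiperiodic vector. The other two maps are the rotations by the angles $\pi s\xi_{n_2}+\varphi$ and $\pi s\xi_{n_3}-\varphi'$. Each adds $\pi s$ to the increment.

So $v'$ makes a full turn. In particular, at some $x$, it is a positive multiple of $(1,1)^t$.

{\bf 2.} \ At this point, Lemma~\ref{le:one} applies to both cores. Since $\|B_J^{-1}\|=\|B_J\|$, we get
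\[
\|B_{[n_1,n_4)}\|\ge c\,\|\cM_{j+1}v'\|\ge c\,e^{(1-Cw)\Lambda}\,\|B_{[n_2,n_3)}\|^{-1}.
\]
The complement of the cores in $J_j\cup J_{j+1}$ consists of three intervals. By Proposition~\ref{pro:upper} and \eqref{eq:Gamma}, one has $\log\|B_J\|\le2w^{1/3}\Lambda$ on each of them. This implies the lemma.
\end{proof}

\subsection{Proof of Proposition~\ref{pro:initial}}
By Proposition~\ref{pro:upper}, for $|\im x|\le3$,
\[
\log\|P_j\|\le(\tfrac12+2w^{1/3})\Lambda,\qquad \log\|P_{j+1}P_j\|\le(1+2w^{1/3})\Lambda .
\]
We apply Lemma~\ref{le:Cartan} to $P_{j+1}P_j$, with $r=1/2$, at the point given by Lemma~\ref{le:two}. We find that
\[
\log\|P_{j+1}P_j\|\ge(1-w^{1/6})\Lambda
\]
outside a set of $x\in\T$ of measure at most $C\exp(-cw^{-1/6})$. For such $x$, both $\log\|P_j\|$ and $\log\|P_{j+1}\|$ equal $\frac12\Lambda+O(w^{1/6}\Lambda)$.

Up to end factors whose norms have logarithms $O(\Lambda+q)$, the matrix $M_N$ is a product of $m=2hN/q+O(1)$ consecutive matrices $P_j$. Outside the union of the exceptional sets, Lemma~\ref{le:AP} applies with $\mu=e^{\Lambda/3}$. It gives
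\[
\log\|M_N\|=\tfrac12m\Lambda\,(1+O(w^{1/6}))+O(\Lambda+q)=Ng^2(1+O(w^{1/6})).
\]
As $w^{1/6}=\lambda^{\varepsilon/90}$ and $\beta=\varepsilon/100$, the proposition follows. \qed

\section{Proof of the main Theorem}\label{s:main}
We put
\[
\tau=\frac1{400\nu},\qquad K=\frac2\tau,\qquad \sigma=\frac{\beta}{20K\nu},\qquad n_0=\lceil\lambda^{-5\nu}\rceil .
\]
\subsection{Ergodic averages}
In section~\ref{s:arith}, we prove
\begin{Le}\label{le:erg}
Let $E\in[-2,2]$, $N\ge\lambda^{-2\nu}$ and $n\le2N^\tau$. For all real $x,y$ and $t\in[-1,1]$,
\begin{gather}
\Big|\frac1N\sum_{j=0}^{N-1}u_n(T^j(x,y))-L_n\Big|\le CN^{-\tau},\label{eq:erg}\\
u_N(x+it,y)\le L_n+C|t|+CN^{-\tau}.\label{eq:unif}
\end{gather}
\end{Le}

\subsection{The inductive step}
Let $E\in\cE_\delta$. We denote by $\cP(n)$ the statement
\[
\mes\{x\in\T:\ |u_n(x,y)-g^2|>g^2/20\}\le\exp(-n^\sigma)\quad\text{for every } y\in\T .
\]
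A point $(x,y)\in\T^2$ is {\it $(n,N)$-regular} if $u_n$ and $u_{2n}$ differ from $g^2$ by at most $g^2/10$ at all the points $T^j(x,y)$, $0\le j\le N$. We put $\hat L_n=2L_{2n}-L_n$.
\begin{Le}\label{le:step}
Let $n_0\le n\le N\le\exp(n^\sigma/2)$, and assume $\cP(n)$ and $\cP(2n)$. Then
\begin{equation}\label{eq:LN}
|L_N-\hat L_n|\le Cn/N .
\end{equation}
If, moreover, $N\ge n^K$, then, for real $x,y$ and $t\in[-1,1]$,
\begin{gather}
u_N(x+it,y)\le\hat L_n+C|t|+CN^{-\tau/2},\label{eq:up}\\
u_N(x,y)\ge\hat L_n-CN^{-\tau}\quad\text{if $(x,y)$ is $(n,N)$-regular},\label{eq:low}\\
\mes\{x\in\T:\ |u_N(x,y)-\hat L_n|>N^{-\tau/4}\}\le C\exp(-cN^{\tau/4}).\label{eq:LDT}
\end{gather}
\end{Le}
\begin{proof}
At a regular point, Lemma~\ref{le:AP} applies to consecutive blocks of length $n$, with $\mu=\exp(0.9\,ng^2)>N$. Averaging over the $n$ possible positions of the first block, we get
\begin{equation}\label{eq:APav}
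u_N=\frac1N\sum_{j=0}^{N-1}(2u_{2n}-u_n)\circ T^j+O(n/N).
\end{equation}
For each $y$, the non-regular $x$ form a set of measure at most $2(N+1)e^{-n^\sigma}\le4/N$. Integrating \eqref{eq:APav}, we obtain \eqref{eq:LN}.

Let $N\ge n^K$. Then \eqref{eq:APav} and \eqref{eq:erg} give \eqref{eq:low}. For $n'=\lceil N^\tau\rceil$, estimate \eqref{eq:LN} gives $L_{n'}\le\hat L_n+CN^{-\tau/2}$. So \eqref{eq:up} follows from \eqref{eq:unif} with $n'$ in place of $n$.

Finally, we cover $\T$ by at most $2/r$ intervals of length $r=N^{-\tau/2}$. Each of them contains a regular $x$. At this point, we apply Lemma~\ref{le:Cartan} to $M_N(\cdot,y)$. By \eqref{eq:up} and \eqref{eq:low}, we may take $M=N(\hat L_n+Cr)$ and $m=CNr$. Choosing $t=cN^{\tau/4}$ in that lemma and summing over the intervals, we get \eqref{eq:LDT}.
\end{proof}

\subsection{Completing the proof of Theorem~\ref{th:L}}
We check by induction that, for all $N\ge n_0$,
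\begin{equation}\label{eq:ind}
\cP(N)\ \text{holds, and}\quad |L_N-g^2|\le3\lambda^\beta g^2-N^{-1/4}.
\end{equation}
If $N\le n_0^{2K}$, this follows from Proposition~\ref{pro:initial}, since $N^\sigma\le\lambda^{-\beta}$ and $N^{-1/4}\le\lambda^\beta g^2$.

Let $N>n_0^{2K}$ and $n=\lfloor N^{1/K}\rfloor$. By \eqref{eq:LN}, both $L_{n^2}$ and $L_N$ are within $C/n$ of $\hat L_n$. By the induction hypothesis for $n^2$, both $\hat L_n$ and $L_N$ then differ from $g^2$ by at most
\[
3\lambda^\beta g^2-n^{-1/2}+C/n\le3\lambda^\beta g^2-N^{-1/4}.
\]
As $N^{-\tau/4}\le n^{-1/2}\ll g^2$ and $\sigma<\tau/4$, estimate \eqref{eq:LDT} implies $\cP(N)$. This proves \eqref{eq:ind}. Letting $N\to\infty$, we obtain Theorem~\ref{th:L}. \qed

\section{Localization: the proof of Theorem~\ref{th:AL}}\label{s:AL}
We choose $\lambda_0$ so that the results of section~\ref{s:main} hold on $\cE_{\delta/3}$. We fix $\lambda$, $\omega$ and $x$. In this section, constants may depend on them, and $N$ is large. We put
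\[
n=\lceil(2\log2N)^{1/\sigma}\rceil,\qquad D=D_N=\lfloor\exp((\log N)^{2/\sigma})\rfloor .
\]
Thus Lemma~\ref{le:step} applies to $(n,N)$ and to $(n,2N)$. Moreover, $e^{Cn}N^C=D^{o(1)}$ and $\log D=N^{o(1)}$. Let $H_j(y)$ be the restriction of $H$ to $[-j,j]$.

\subsection{Elimination of double resonances}
\begin{Le}\label{le:elim}
For almost every $y$ and all sufficiently large $N$, the following holds. Let $E\in\cE_\delta$ be within $e^{-N^2}$ of an eigenvalue of $H_j(y)$ for some $j\le N^{3/\tau}$. Then, at the energy $E$,
\[
|u_{N'}(T^d(x,y))-g^2|\le g^2/10\qquad\text{for}\quad D\le|d|\le5D,\quad N'\in\{N,2N\}.
\]
\end{Le}
\begin{proof}
{\bf 1.} \ For real $y$, the eigenvalues $E_1(y)<E_2(y)<\dots$ of $H_j(y)$ are simple. So the discriminant of its characteristic polynomial is a nonzero trigonometric polynomial in $y$, of degree at most $N^C$. For all $j\le N^{3/\tau}$, we discard the $y\in\T$ that lie within $D^{-1/2}$ of the real part of one of its zeros. Their measure is at most $N^CD^{-1/2}$.

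If $y_0$ is not discarded, each $E_i$ is analytic and bounded by $3$ for $|y-y_0|<D^{-1/2}$. Hence
\begin{equation}\label{eq:slow}
|E_i(y)-E_i(y_0)|\le CD^{-1/2}\qquad\text{for complex $y$ with}\quad |y-y_0|\le7/D .
\end{equation}

{\bf 2.} \ Fix $j,i,d,N'$, and cover $\T$ by at most $2/r$ intervals of length $r=N^{-\tau/2}/|d|$. It suffices to consider an interval $Y$ containing a non-discarded point $y_0$ such that $E_*=E_i(y_0)\in\cE_{\delta/2}$. For $|y-y_0|\le7r$, let $f(y)$ be the matrix $M_{N'}(T^d(x,y))$ at the energy $E_i(y)$.

The functions $u_n$ and $u_{2n}$ are Lipschitz in the real variables $(x,y,E)$, with constant $e^{Cn}$. In particular,
\begin{equation}\label{eq:Lip}
|\hat L_n(E)-\hat L_n(E_*)|\le1/N\qquad\text{for real $E$ with}\quad|E-E_*|\le D^{-1/4}.
\end{equation}

{\bf 3.} \ Let us check that
\begin{equation}\label{eq:fup}
\log\|f(y)\|\le N'(\hat L_n(E_*)+CN^{-\tau/2}),\qquad |y-y_0|\le7r .
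\end{equation}
Write $T^d(x,y)=(x',y')$. Then $|\im x'|\le7N^{-\tau/2}$ and $|\im y'|\le7/D$. We regard $x',y'$ and $E$ as independent variables. For real $y'$ and real $E$ as in \eqref{eq:Lip}, the required bound for $u_{N'}$ is \eqref{eq:up}.

The function $u_{N'}$ is subharmonic in $y'$ and in $E$, and it is bounded by $C$ for $|\im y'|\le1/N$, $|E|\le3$. By the three lines theorem, passing to complex $y'$ adds at most $CN/D$. Next, we apply the two constants theorem in the two halves of the disk $|E-E_*|\le D^{-1/4}$. By \eqref{eq:slow}, passing to $E=E_i(y)$ adds at most $CD^{-1/4}$. This proves \eqref{eq:fup}.

{\bf 4.} \ As $y$ runs over $Y$, the point $x'$ runs over an interval of length $N^{-\tau/2}>4/N$. By $\cP(n)$ and $\cP(2n)$, there is $y_1\in Y$ such that, at the energy $E_*$, the functions $u_n$ and $u_{2n}$ differ from $g^2$ by at most $g^2/20$ at all the points $T^l(x'(y_1),y'(y_0))$, $0\le l\le N'$.

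Replacing $y'(y_0)$ by $y'(y_1)$ and $E_*$ by $E_i(y_1)$ changes these values by at most $e^{Cn}ND^{-1/2}=o(1)$. So $T^d(x,y_1)$ is $(n,N')$-regular at the energy $E_i(y_1)$. By \eqref{eq:low} and \eqref{eq:Lip},
\[
\log\|f(y_1)\|\ge N'(\hat L_n(E_*)-CN^{-\tau}).
\]

{\bf 5.} \ By Lemma~\ref{le:Cartan}, $\frac1{N'}\log\|f(y)\|$ is within $N^{-\tau/4}$ of $\hat L_n(E_*)$ for all $y\in Y$ outside a set of measure $Cr\exp(-cN^{\tau/4})$. By \eqref{eq:ind}, $|\hat L_n-g^2|\le9\lambda^\beta g^2$. A change of the energy by $e^{-N^2}$ changes $u_{N'}$ by $o(1)$. So the required inequality holds for these $y$.

We sum over $Y,j,i,d,N'$. For a given $N$, the statement fails on a set of measure at most
\[
N^CD^{-1/2}+N^CD\exp(-cN^{\tau/4}).
\]
This is summable in $N$, and the Borel--Cantelli lemma completes the proof.
\end{proof}

\subsection{Decay of generalized eigenfunctions}
Let $y$ be as in Lemma~\ref{le:elim}. Let $E\in\cE_\delta$, and let $\psi$ be a real solution to $H\psi=E\psi$ with $\|\Psi_0\|=1$ and $\|\Psi_l\|\le C(1+|l|)$. By Shnol's theorem, such a solution exists for spectrally almost every $E$. So it suffices to prove that $\psi$ decays exponentially.

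{\bf 1.} \ For $l\in\Z$ and $m\ge1$, put $P_-=M_m(T^{l-m}(x,y))$ and $P_+=M_m(T^l(x,y))$. One has
\begin{equation}\label{eq:Cramer}
\|P_+P_-\|\,\|\Psi_l\|\le\|P_-\|\,\|\Psi_{l+m}\|+\|P_+\|\,\|\Psi_{l-m}\| .
\end{equation}
Indeed, take unit vectors $a_0,b_0$ with $\det(P_+P_-a_0,b_0)=\|P_+P_-\|$, and put $a=P_-a_0$, $b=P_+^{-1}b_0$. Then \eqref{eq:Cramer} follows from the identity $\det(a,b)\Psi_l=\det(\Psi_l,b)a+\det(a,\Psi_l)b$.

{\bf 2.} \ Let $m=N^3$. By \eqref{eq:unif}, $u_m$ and $u_{2m}$ are at most $L+o(1)$ on $\T^2$. By \eqref{eq:erg}, the mean of $u_{2m}$ over $N^{3/\tau}$ consecutive points of an orbit is $L+o(1)$. As $L>0$, one has $u_{2m}\ge\frac34L$ at all but a fraction $o(1)$ of these points.

Hence there is $j\in[1,N^{3/\tau}]$ such that $u_{2m}(T^{l-m}(x,y))\ge\frac34L$ for both $l=\pm(j+1)$. By \eqref{eq:Cramer}, $|\psi_{\pm(j+1)}|\le e^{-mL/3}$. Restricting $\psi$ to $[-j,j]$, we see that $E$ is within $e^{-N^2}$ of an eigenvalue of $H_j(y)$.

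{\bf 3.} \ Now let $2D\le|l|\le4D$ and $m=N\lfloor D/N\rfloor$. By Lemma~\ref{le:elim}, we can apply Lemma~\ref{le:AP}, with blocks of length $N$, to $P_-$, to $P_+$ and to $P_+P_-$. We get
\[
\log\|P_\pm\|\ge0.7\,g^2m-CN,\qquad \|P_+P_-\|\ge e^{-CN}\|P_+\|\|P_-\| .
\]
By \eqref{eq:Cramer}, $\|\Psi_l\|\le e^{-g^2D/2}\le e^{-g^2|l|/8}$. The intervals $[2D_N,4D_N]$ cover all large integers. This completes the proof of Theorem~\ref{th:AL}. \qed

\section{Proof of the arithmetic lemmas}\label{s:arith}
\subsection{Proof of Lemma~\ref{le:Gauss}}
In steps 1--3, we regard $g$ in \eqref{eq:B} as a complex variable with $|g|\sqrt q\le\ell^{-2}$. We show that the product in \eqref{eq:B} then has norm at most $2$. By the Cauchy estimates, this gives $\|F_j\|\le2\eta^j$ for the original $g$, and hence the first statement.

{\bf 1.} \ For an interval $J=[a,a+m)\subset[0,q)$, put $\Sigma_J=\sum_{n\in J}X_n$. One has $x_{a+n}=x_a+n(y+a\omega)+\binom n2\omega$. So each entry of $\Sigma_J$ is a sum of two terms of the form
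\[
O(|g|)\sum_{n=0}^{m-1}c_ne(\pm na\omega),\qquad c_n=e\big(\pm(ny+\tbinom n2\omega)\big)e^{2ijkn},\quad j\in\{0,\pm1\}.
\]
As $|\im y|\le1/q$, the moduli $|c_n|$ are bounded and monotone.

By \eqref{eq:R}, $\dist(l\omega,\Z)\ge\frac12\dist(lp/q,\Z)$ for $0<l<q$. For real $y$, expanding the square of the modulus of the last sum, we bound it by $q+\sum_{0<l<q}\dist(l\omega,\Z)^{-1}\le Cq\ell$. Summation by parts extends this bound to complex $y$.

The large sieve inequality \cite[Theorem 7.7]{IK} states that, for points $t_a$ that are $d$-separated modulo $1$,
\[
\sum_a\Big|\sum_{n=0}^{m-1}c_ne(nt_a)\Big|^2\le(m+1/d)\sum_n|c_n|^2 .
\]
We use it with $t_a=\pm a\omega$ and $d=1/(2q)$. Thus,
\begin{equation}\label{eq:sieve}
\|\Sigma_J\|^2\le C|g|^2q\ell,\qquad \sum_{a=0}^{q-m}\|\Sigma_{[a,a+m)}\|^2\le C|g|^2qm .
\end{equation}

{\bf 2.} \ We use a dyadic argument of Rademacher--Menshov type. Let $r=\lceil\log_2q\rceil$. For an integer $a_0\in[0,2^r)$ and $0\le j\le r$, let $\mathcal J_j$ be the partition of $[0,q)$ by the points of $a_0+2^j\Z$. Let $\mathcal J_{r+1}=\{[0,q)\}$, and put $s_j=\sum_{J\in\mathcal J_j}\|\Sigma_J\|^2$.

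A given interval of length $2^j$ belongs to $\mathcal J_j$ for a fraction $2^{-j}$ of the $a_0$, and $\mathcal J_j$ contains at most two shorter intervals. By \eqref{eq:sieve}, the mean of $s_j$ over $a_0$ is at most $C|g|^2q\ell$. So we can choose $a_0$ such that
\[
\Theta:=s_0+\dots+s_r\le C|g|^2q\ell^2\le C\ell^{-2}.
\]

{\bf 3.} \ Let $\rho_J=\|\prod_{n\in J}(I+X_n)-I-\Sigma_J\|$, the product being ordered as in \eqref{eq:B}. If $J$ is the union of adjacent intervals $J'$ and $J''$, then
\[
\rho_J\le\rho_{J'}+\rho_{J''}+(\|\Sigma_{J'}\|+\rho_{J'})(\|\Sigma_{J''}\|+\rho_{J''}).
\]
So the sums $\varrho_j=\sum_{J\in\mathcal J_j}\rho_J$ satisfy $\varrho_0=0$ and $\varrho_{j+1}\le\varrho_j+\varrho_j^2+s_j$. As $4(r+1)\Theta\le1$, induction gives $\varrho_j\le2\Theta$ for all $j\le r+1$. With \eqref{eq:sieve}, this bounds the whole product by $2$.

{\bf 4.} \ Let $z\in\cR_s$ and $t=y-sk/\pi$. Then $qt+\binom q2\omega\in\Z$, and the coefficient in question has modulus $g\,|\sum_{n=0}^{q-1}e(nt+\binom n2\omega)|$. Put
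\[
t_0=t+\tbinom q2h/q^3,\qquad a_n=e\big(nt_0+\tbinom n2p/q\big).
\]
As $\omega=p/q+h/q^2$, one has $qt_0+\binom q2p/q\in\Z$. So the sequence $a_n$ is $q$-periodic, and
\[
\Big|\sum_{n=0}^{q-1}a_n\Big|^2=\sum_{l=0}^{q-1}a_l\sum_{n=0}^{q-1}e(nlp/q)=q .
\]
The ratio $e(nt+\binom n2\omega)/a_n$ equals $1$ at $n=0$ and has variation $O(h)$ on $[0,q]$. As in step 1, the partial sums of the $a_n$ are $O(\sqrt{q\ell})$. Summing by parts, we find that the modulus equals $G+O(Gh\sqrt\ell)=G+O(\eta^2)$. \qed

\subsection{Proof of Lemma~\ref{le:erg}}
{\bf 1.} \ Let $k_0=\lfloor N^{1/(20\nu)}\rfloor$. For $l\in\Z^2$ with $0<|l|_\infty\le k_0$, let $a_l$ be the mean of $e(l\cdot T^j(x,y))$ over $0\le j<N$. If $l_1=0$, then $|a_l|\le(k_0/\lambda)^\nu/N$ by \eqref{eq:D}. If $l_1\ne0$, van der Corput's inequality and \eqref{eq:D} give
\[
|a_l|^2\le Ck_0^{-6}+\max_{1\le m\le k_0^6}\frac{C}{N\,\dist(ml_1\omega,\Z)}\le Ck_0^{-6}+\frac{C(k_0^7/\lambda)^\nu}{N}.
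\]
In both cases, $|a_l|\le Ck_0^{-3}$. By the Erd\H os--Tur\'an--Koksma inequality \cite[Chapter 2]{KN}, the frequency of visits of the orbit to a rectangle differs from its area by at most
\[
C\Big(k_0^{-1}+\sum_l|a_l|\Big)\le CN^{-1/(20\nu)}.
\]

{\bf 2.} \ Fix $t\in[-1,1]$ and put $u(x,y)=u_n(x+it,y)$. Then $0\le u\le C$. As $\det M_n=1$, the function $u$ is a strictly increasing function of ${\rm tr}\,M_n^*M_n$. The latter is a real trigonometric polynomial in $(x,y)$, of degree at most $2n^2$ in each variable.

We divide $\T^2$ into $k_1^2$ equal squares, $k_1=\lceil N^{1/(60\nu)}\rceil$. For all but finitely many $a$, the level set $\{u=a\}$ is a smooth curve that meets each circle of the grid in at most $4n^2$ points. By Harnack's theorem, it has at most $Cn^4$ components. So it meets at most $Cn^4k_1$ squares. By step 1, the frequency of visits to $\{u>a\}$ differs from the area of this set by at most
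\[
Ck_1^2N^{-1/(20\nu)}+Cn^4/k_1\le CN^{-\tau}.
\]
Integrating in $a$, we see that the mean of $u$ along the orbit is $L_n(t)+O(N^{-\tau})$, where $L_n(t)=\int_{\T^2}u$. For $t=0$, this is \eqref{eq:erg}.

{\bf 3.} \ By subharmonicity, $L_n(t)$ is convex. It is bounded on $[-1,1]$, so $L_n(t)\le L_n+C|t|$. Splitting $M_N$ into blocks of length $n$ and averaging over the position of the first block, we get
\[
u_N\le\frac1N\sum_{j=0}^{N-1}u_n\circ T^j+\frac{Cn}N .
\]
Together with step 2, this gives \eqref{eq:unif}. \qed

\begin{thebibliography}{99}
\bibitem{B1} J. Bourgain, Positive Lyapounov exponents for most energies, in \emph{Geometric Aspects of Functional Analysis}, Lecture Notes in Math. 1745, Springer, 2000, 37--66.
\bibitem{B2} J. Bourgain, On the spectrum of lattice Schr\"odinger operators with deterministic potential, I and II, \emph{J. Anal. Math.} 87 (2002), 37--75, and 88 (2002), 221--254.
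\bibitem{B3} J. Bourgain, \emph{Green's Function Estimates for Lattice Schr\"odinger Operators and Applications}, Princeton Univ. Press, 2005.
\bibitem{BG} J. Bourgain and M. Goldstein, On nonperturbative localization with quasi-periodic potential, \emph{Ann. of Math.} 152 (2000), 835--879.
\bibitem{BGS} J. Bourgain, M. Goldstein and W. Schlag, Anderson localization for Schr\"odinger operators on $\Z$ with potentials given by the skew-shift, \emph{Comm. Math. Phys.} 220 (2001), 583--621.
\bibitem{BS} J. Bourgain and W. Schlag, Anderson localization for Schr\"odinger operators on $\Z$ with strongly mixing potentials, \emph{Comm. Math. Phys.} 215 (2000), 143--175.
\bibitem{CS} V. Chulaevsky and T. Spencer, Positive Lyapunov exponents for a class of deterministic potentials, \emph{Comm. Math. Phys.} 168 (1995), 455--466.
\bibitem{D} D. Damanik, Schr\"odinger operators with dynamically defined potentials: a survey, arXiv:1410.2445.
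\bibitem{FK} A. Fedotov and F. Klopp, The complex WKB method for difference equations and Airy functions, arXiv:1810.04918.
\bibitem{GS} M. Goldstein and W. Schlag, H\"older continuity of the integrated density of states for quasi-periodic Schr\"odinger equations and averages of shifts of subharmonic functions, \emph{Ann. of Math.} 154 (2001), 155--203.
\bibitem{GF} M. Griniasty and S. Fishman, Localization by pseudorandom potentials in one dimension, \emph{Phys. Rev. Lett.} 60 (1988), 1334--1337.
\bibitem{HLS1} R. Han, M. Lemm and W. Schlag, Effective multi-scale approach to the Schr\"odinger cocycle over a skew shift base, arXiv:1803.02034.
\bibitem{HLS2} R. Han, M. Lemm and W. Schlag, Weyl sums and the Lyapunov exponent for the skew-shift Schr\"odinger cocycle, arXiv:1807.00233.
\bibitem{H} M. Herman, Une m\'ethode pour minorer les exposants de Lyapounov et quelques exemples montrant le caract\`ere local d'un th\'eor\`eme d'Arnold et de Moser sur le tore de dimension 2, \emph{Comment. Math. Helv.} 58 (1983), 453--502.
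\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic Number Theory}, Amer. Math. Soc., 2004.
\bibitem{K} H. Kr\"uger, An explicit skew-shift Schr\"odinger operator with positive Lyapunov exponent at small coupling, arXiv:1206.1362.
\bibitem{KN} L. Kuipers and H. Niederreiter, \emph{Uniform Distribution of Sequences}, Wiley, 1974.
\bibitem{L} B. Ya. Levin, \emph{Lectures on Entire Functions}, Amer. Math. Soc., 1996.
\bibitem{N} A. I. Neishtadt, The separation of motions in systems with rapidly rotating phase, \emph{J. Appl. Math. Mech.} 48 (1984), 133--139.
\bibitem{PF} L. Pastur and A. Figotin, \emph{Spectra of Random and Almost-Periodic Operators}, Springer, 1992.
\bibitem{SW} Y. Shi and L. Wen, All coupling Anderson localization in the quantum kicked rotor model, arXiv:2611.18320.
\bibitem{T1} D. J. Thouless, Quantization of particle transport, \emph{Phys. Rev. B} 27 (1983), 6083--6087.
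\bibitem{T2} D. J. Thouless, Localization by a potential with slowly varying period, \emph{Phys. Rev. Lett.} 61 (1988), 2141--2143.
\bibitem{Q} \emph{All coupling localization for quadratic skew-shift Schr\"odinger operators}, preprint, arXiv:2612.36474.
\end{thebibliography}
\end{document}
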